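\documentclass{amsart}
\usepackage{fullpage,parskip,amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\rX}{\widetilde{\mathcal{X}}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\inp}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\tfib}{tfib}

\title{A Mutation-Invariant Stable Homotopy Type for Odd Khovanov Homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sarkar-Scaduto-Stoffregen lifted odd Khovanov homology to a spectrum by realizing each sign in its differential as a reflection of one fixed coordinate. We frame the cube of resolutions differently, using the nonnegative subspaces of a quadratic form on the domains of a link diagram. The resulting stable homotopy type is a link invariant and is unchanged by Conway mutation, which lifts a theorem of Bloom to spectra. It splits into two copies of its reduced version, satisfies product formulas for split unions and connected sums, and takes mirrors to Spanier-Whitehead duals.
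\end{abstract}

\maketitle

\section{Introduction}

Odd Khovanov homology, introduced in \cite{ORS}, is a categorification of the Jones polynomial which agrees with Khovanov homology modulo $2$. It has an unreduced version $\mathit{Kh}_o$ and a reduced version $\widetilde{\mathit{Kh}}_o$. Two of its notable features are that $\mathit{Kh}_o$ is the sum of two copies of $\widetilde{\mathit{Kh}}_o$ (see \cite{ORS}), and that it is invariant under Conway mutation, for all links and over $\Z$ (see \cite{Blo}, and \cite{Weh}, \cite{KWZ}, \cite{KWZ2} for the even theory).

Following the program of \cite{CJS}, Lipshitz-Sarkar (\cite{LS}) refined even Khovanov homology to a spectrum. This spectrum takes split unions to smash products and mirrors to duals (see \cite{LLS}). Sarkar-Scaduto-Stoffregen (\cite{SSS}) then refined the odd theory, but the structure of their spectrum is much less clear. Computations of its second Steenrod square in \cite{Sch} and \cite{Raj} indicate that it does not inherit all the formal properties of its homology. See \cite{Kar} for split unions of two-strand torus links, and \cite{Joh} for products and duals of framed $1$-flow categories. To our knowledge, no refinement built from the cube of resolutions, even or odd, has been shown to be mutation invariant. This leaves the problem of whether Bloom's theorem, and the other structural properties of odd Khovanov homology, can hold at the level of spectra.

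Our approach has a parallel in Tao's work on link Floer homology (\cite{Tao}). There a sign assignment is treated as the first layer of a system of framings. The next layer, the \textit{frame assignment}, is specified by explicit paths in orthogonal groups, and Tao shows that the same signs can support different Steenrod squares. Here we give the signs of \cite{ORS} new framings. To each face of the cube we attach a vector space, chosen from a contractible family, whose orientations recover the signs. Contractibility provides coherence in all dimensions at once, so we obtain a spectrum and not only a Steenrod square.

\begin{theorem}\label{thm1}
For each oriented link $L$ and $j\in\Z$ there are finite spectra $\X^j(L)$ and $\rX^j(L)$, whose homotopy types are invariants of $L$, with
\[H^i(\X^j(L))\cong \mathit{Kh}_o^{i,j}(L),\qquad H^i(\rX^j(L))\cong\widetilde{\mathit{Kh}}_o^{i,j}(L).\]
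For any diagram they have cell structures whose cochain complexes are the odd Khovanov complexes, and the skein exact sequences come from cofiber sequences.
\end{theorem}

Our main result is that these spectra do not see mutation. As usual, a mutant keeps the orientation of the outer tangle, and the orientation of the whole inner tangle is reversed if necessary.

\begin{theorem}\label{thm2}
If $L'$ is a Conway mutant of $L$, then $\X^j(L')\simeq\X^j(L)$ and $\rX^j(L')\simeq\rX^j(L)$ for all $j$.
\end{theorem}

The other formal properties lift as well. Write $mL$ for the mirror of $L$.

\begin{theorem}\label{thm3}
\begin{enumerate}
\item $\X^j(L)\simeq\rX^{j-1}(L)\vee\rX^{j+1}(L)$.
\item $\X^j(L_1\sqcup L_2)\simeq\bigvee_{j_1+j_2=j}\X^{j_1}(L_1)\wedge\X^{j_2}(L_2)$.
\item $\rX^j(L_1\# L_2)\simeq\bigvee_{j_1+j_2=j}\rX^{j_1}(L_1)\wedge\rX^{j_2}(L_2)$, for a sum along any components.
\item $\X^j(mL)$ and $\rX^j(mL)$ are Spanier-Whitehead dual to $\X^{-j}(L)$ and $\rX^{-j}(L)$.
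\end{enumerate}
\end{theorem}

\begin{cor}\label{cor}
Khovanov homology with $\Z/2$ coefficients carries a mutation-invariant action of the Steenrod algebra which satisfies the Cartan formula for split unions. Every $Sq^n$ is nonzero for some knot, so $\X^j(L)$ is not in general a wedge of Moore spectra.
\end{cor}

\begin{remark}
We do not identify our spectra with those of \cite{SSS}, and we make no claim about the mutation invariance of theirs. Several ideas are borrowed. Deriving the odd signs from orientations of vector spaces parallels the homology orientations of \cite{Sca}. Gluing tangles by means of multicategories follows \cite{LLS2}. Proving mutation invariance by showing that rotation acts trivially on an algebra of four-ended tangles is the strategy of \cite{KWZ}.
\end{remark}

\textbf{Organization of the paper.} In Section 2, we recall the odd Khovanov complex. \\ In Section 3, we introduce the quadratic form. \\ In Section 4, we construct a contractible space of maps for each face of the cube. \\ In Section 5, we assemble these maps into spectra. \\ In Section 6, we recover the sign assignment. \\ In Section 7, we prove Theorem \ref{thm1}. \\ In Section 8, we prove Theorem \ref{thm3}. \\ In Section 9, we prove Theorem \ref{thm2}. \\ Finally, in Section 10, we prove Corollary \ref{cor}.

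\section{The Cube of Resolutions}

We fix the following notation; see \cite{ORS} for details. All links are nonempty.

\begin{itemize}
\item $D$ is an oriented link diagram in the plane with $n=n_++n_-$ crossings. For $u\in\{0,1\}^n$, $S_u$ is the set of circles in the resolution $u$, and $|u|=\sum_c u_c$.

\item For a finite set $S$, the lattice $\Z^S$ has basis $\{x_C\}_{C\in S}$, and $V(S)$ is the sublattice of vectors with coordinate sum zero. A \textit{generator} over $u$ is a subset of $S_u$, viewed up to sign as a monomial in $\Lambda^*\Z^{S_u}$. The circles in the subset are labelled $X$ and the others are labelled $1$.

\item A merge acts on exterior algebras by identifying two variables. A split into $C_1,C_2$ acts by $\xi\mapsto(x_{C_1}-x_{C_2})\wedge\xi$. The order of $C_1,C_2$ is determined by an arrow drawn at the crossing.

\item The two composites around a square are nonzero and agree up to sign, unless the square is a \textit{ladybug}: one circle is split by either crossing and merged again by the other. Up to orientation-preserving homeomorphism of $S^2$ there are two kinds of ladybug with arrows, and reversing one arrow exchanges them.

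\item An \textit{edge assignment} is a choice of signs on the edges making all other squares anticommute, such that the product of the four signs is $+1$ on one kind of ladybug and $-1$ on the other. The resulting complex $\bigoplus_u\Lambda^*\Z^{S_u}$ is independent of all choices up to isomorphism (\cite{ORS}, \cite{Put}). The reduced complex is $\bigoplus_u\Lambda^*V(S_u)$.

\item The summand $\Lambda^k\Z^{S_u}$ has bigrading
\[(i,j)=(|u|-n_-,\ |S_u|-2k+|u|+n_+-2n_-).\]
For $\Lambda^kV(S_u)$ we subtract $1$ from $j$.
\end{itemize}

For $u\le w$, let $D_{uw}$ be the planar graph obtained by resolving the crossings where $u$ and $w$ agree and keeping the others as vertices. A component $\Gamma$ of $D_{uw}$ corresponds to a component of the saddle cobordism from $u$ to $w$. It has nonempty sets of inputs $\inp(\Gamma)\subset S_u$ and outputs $\out(\Gamma)\subset S_w$, a genus $g(\Gamma)$, and
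\[n(\Gamma)=2g(\Gamma)-2+|\inp(\Gamma)|+|\out(\Gamma)|\]
vertices. In any ordering of its saddles, the number of splits is
\[d(\Gamma)=|\out(\Gamma)|-1+g(\Gamma)=\tfrac12\big(n(\Gamma)+|\out(\Gamma)|-|\inp(\Gamma)|\big).\]
The sum $d(u,w)=\sum_\Gamma d(\Gamma)$ is additive under concatenation of faces.

\section{The Quadratic Form on Domains}

Color the regions of $D$ as a checkerboard with the unbounded region white, and orient each edge of $D$ as the boundary of a black region. Both resolutions of a crossing respect these orientations. Each circle $C$ in a resolution therefore gives a $1$-cycle $[C]$, the sum of its edges. A \textit{domain} is a real linear combination of bounded regions. We identify a domain with its boundary, so that domains are the same as real $1$-cycles.

At a crossing $c$, let $m_1,\dots,m_4$ be the multiplicities of a domain in the four corners. We number the corners counterclockwise, so that the $0$-resolution joins corners $2$ and $4$. Put
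\[\alpha_c=m_2-m_4,\qquad\beta_c=m_3-m_1,\qquad Q(\phi,\psi)=\sum_c\alpha_c(\phi)\beta_c(\psi).\]
The other allowed numbering negates both $\alpha_c$ and $\beta_c$, so $Q$ is well defined. The cycle space of $D_{uw}$ is
\[H_{uw}=\{\phi:\ \alpha_c(\phi)=0\text{ if }w_c=0,\ \ \beta_c(\phi)=0\text{ if }u_c=1\}.\]
In particular, $K_u:=H_{uu}$ has the basis $\{[C]\}_{C\in S_u}$.

\begin{lemma}\label{orth}
$Q$ is symmetric. For $u\le v\le w$, the subspaces $H_{uv}$ and $H_{vw}$ of $H_{uw}$ are orthogonal, and their intersection is $K_v$.
\end{lemma}

\begin{proof}
We have $\alpha_c\wedge\beta_c=\sum_{i\in\Z/4}m_i\wedge m_{i+1}$, which has one term for each half-edge at $c$. The two ends of an edge contribute opposite terms. Hence $\sum_c\alpha_c\wedge\beta_c=0$, and $Q$ is symmetric.

If $v_c=0$ then $\alpha_c$ vanishes on $H_{uv}$, and if $v_c=1$ then $\beta_c$ vanishes on $H_{vw}$. This gives the other two statements.
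\end{proof}

The space $H_{uw}$ is the orthogonal sum of the cycle spaces $H_\Gamma$ of the components of $D_{uw}$. Let $B_\Gamma\subset H_\Gamma$ be spanned by the inputs and outputs. Since $\Gamma$ is connected, a cycle in $K_u\cap K_w\cap H_\Gamma$ has the same coefficient on every edge of $\Gamma$. So each $t\in B_\Gamma$ can be written as
\begin{equation}\label{pot}
t=\sum_{C\in\out(\Gamma)}\theta_C[C]-\sum_{C\in\inp(\Gamma)}\theta_C[C],
\end{equation}
where the \textit{potential} $\theta$ is unique up to adding a constant.

\begin{lemma}\label{sig}
The radical of $Q$ on $H_\Gamma$ is $B_\Gamma$, and $H_\Gamma/B_\Gamma$ has signature $(g(\Gamma),g(\Gamma))$.
\end{lemma}

\begin{proof}
By Lemma \ref{orth}, $B_\Gamma$ lies in the radical. Consider the map $(\alpha,\beta)\colon H_\Gamma\to\R^{n(\Gamma)}\oplus\R^{n(\Gamma)}$ given by the vertices of $\Gamma$. Its source has dimension $n(\Gamma)+1$ and its kernel is a line. Its image is isotropic for the standard symplectic form because $Q$ is symmetric, so the image is Lagrangian.

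If $\phi$ is in the radical, then $(\alpha(\phi),0)$ is symplectically orthogonal to the image. It is therefore the image of some $\phi'$. Then $\phi'\in K_w$ and $\phi-\phi'\in K_u$, so $\phi\in B_\Gamma$.

The quotient $H_\Gamma/B_\Gamma$ has dimension $2g(\Gamma)$. Order the saddles of $\Gamma$, and at each split choose one of the two new circles. A circle created at $c$ has $\alpha_c\ne0$, while all earlier circles have $\alpha_c=0$. So the $d(\Gamma)$ chosen circles and the inputs are linearly independent. By Lemma \ref{orth} they span an isotropic subspace, and its dimension is $\dim B_\Gamma+g(\Gamma)$. This forces the stated signature.
\end{proof}

\section{Admissible Pairs}

We now attach to each face a vector space and a map between orthants. Write $\R_+=[0,\infty)$.

\begin{definition}\label{adm}
An admissible pair on a component $\Gamma$ of $D_{uw}$ consists of a linear subspace $W\subset H_\Gamma$ and a proper continuous map $f\colon W\times\R_+^{\inp(\Gamma)}\to\R_+^{\out(\Gamma)}$ such that:
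\begin{enumerate}
\item $\dim W=d(\Gamma)$, $W\cap K_u=0$, and $Q(t,t)\ge0$ for all $t\in W$.
\item If $g(\Gamma)=0$, so that $H_\Gamma=B_\Gamma$, then for every $t\in W$ with potential $\theta$, every $r$, and every output $C$,
\begin{align}
\max_{\inp}\theta&\le\max_{\out}\theta,\label{ineq1}\\
\theta_C+f_C(t,r)&\le\max\Big(\max_{\out}\theta,\ \max_{\inp}(\theta+r)\Big).\label{ineq2}
\end{align}
\item If $\Gamma$ has no vertices, so that $W=0$, then $f$ is the identity.
\end{enumerate}
An admissible pair on a union of components is a choice of one on each. We take the direct sum of the subspaces and the product of the maps.
\end{definition}

\begin{lemma}\label{filt}
If $r\in\R_+^{\inp(\Gamma)}$ has $k$ nonzero coordinates, then $f(t,r)$ has at most $k+d(\Gamma)$.
\end{lemma}

\begin{proof}
If $k\ge1$ or $g(\Gamma)\ge1$, then $k+d(\Gamma)\ge|\out(\Gamma)|$ and there is nothing to prove. Otherwise $r=0$ and $g(\Gamma)=0$. Then \eqref{ineq1} and \eqref{ineq2} give $f_C=0$ at an output where $\theta$ is largest.
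\end{proof}

\begin{lemma}\label{comp}
Let $(W_1,f_1)$ and $(W_2,f_2)$ be admissible on $D_{uv}$ and $D_{vw}$. Then the sum $W=W_1+W_2$ is direct, and with
\[f(t_1+t_2,r)=f_2(t_2,f_1(t_1,r))\]
it is an admissible pair on $D_{uw}$.
\end{lemma}

\begin{proof}
Suppose $t_1+t_2\in K_u$. Then $t_2\in H_{uv}\cap H_{vw}=K_v$, so $t_2=0$, and then $t_1=0$. Thus the sum is direct and meets $K_u$ trivially. Both $W$ and $f$ decompose along the components of $D_{uw}$. Dimensions add, $Q$ is nonnegative on $W$ by Lemma \ref{orth}, and $f$ is proper. This gives (1), and (3) is clear.

Now restrict to a component $\Gamma$ of $D_{uw}$ of genus zero. All components of $D_{uv}$ and $D_{vw}$ inside it have genus zero. As in \eqref{pot}, write $t_1+t_2=\theta^w-\theta^u$ with $\theta^u\in K_u$ and $\theta^w\in K_w$. Then
\[\theta^v:=\theta^u+t_1=\theta^w-t_2\]
lies in $H_{uv}\cap H_{vw}=K_v$. So $\theta^u,\theta^v,\theta^w$ give potentials for $t_1$ and $t_2$ simultaneously. Applying \eqref{ineq1} to each piece gives $\max\theta^u\le\max\theta^v\le\max\theta^w$.

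Put $r'=f_1(t_1,r)$. Applying \eqref{ineq2} to each piece gives
\[\max(\theta^w+f)\le\max\big(\max\theta^w,\max(\theta^v+r')\big)\le\max\big(\max\theta^w,\max(\theta^u+r)\big),\]
which is \eqref{ineq2} for $\Gamma$.
\end{proof}

This composition is strictly associative and unital. Consider the simplicial set whose $l$-simplices are continuous families of admissible pairs on $D_{uw}$ over $\Delta^l$, with $f$ proper on the total space. Let $P(u,w)$ be its geometric realization. It carries a tautological vector bundle $W$ and a tautological family of maps $f$. The same definition applies to any union of components.

\begin{lemma}\label{contr}
$P(u,w)$ is contractible, as is its analogue for any union of components.
\end{lemma}

\begin{proof}
It suffices to treat one component $\Gamma$ with at least one vertex. We first show that the space of allowed $W$ is contractible.

If $g(\Gamma)=0$, a complement of $K_u\cap H_\Gamma$ in $B_\Gamma$ is given by a linear formula $\theta|_{\inp}=\mu(\theta|_{\out})$, where each row of $\mu$ sums to $1$. Inequality \eqref{ineq1} says that the entries of $\mu$ are nonnegative. Such matrices form a convex set.

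If $g(\Gamma)>0$, Lemma \ref{sig} shows that $W\oplus(K_u\cap H_\Gamma)$ is a maximal nonnegative subspace of $H_\Gamma$. These correspond to the graphs of linear maps of norm at most $1$ from the positive to the negative part of $H_\Gamma/B_\Gamma$, which form a convex set. Given such a subspace, the choices of $W$ form an affine space.

Next, each $W$ has a standard map $f^W$ depending continuously on $W$. In positive genus put $f^W_C(t,r)=\|t\|+\|r\|$. In genus zero define $f^W$ by equality in \eqref{ineq2}. The latter map is proper: a bound on $f^W$ bounds $\max_{\out}\theta-\min_{\out}\theta$, hence bounds $t$, and hence bounds $r$.

For fixed $W$ the admissible maps form a convex set. Indeed, \eqref{ineq2} is a convex condition, and convex combinations of proper maps into an orthant are proper. Given a family over $\partial\Delta^l$, deform $f$ linearly to $f^W$ in a collar. Then extend $W$ over the interior, and use $f^W$ there.
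\end{proof}

\section{Constructing the Spectra}

For a nonempty finite set $S$, let $Z(S)$ be the one-point compactification of $\R_+^S$. It is a contractible pointed CW complex with one cell for each subset of $S$, besides the basepoint. Its $k$-skeleton $F_kZ(S)$ consists of the basepoint and the points with at most $k$ nonzero coordinates. The cellular chain complex is the Koszul complex $\Lambda^*\Z^S$, whose cycles are $\Lambda^*V(S)$. So $F_kZ(S)$ and $F_kZ(S)/F_{k-1}Z(S)$ are stably wedges of $k$-spheres, with
\begin{equation}\label{hom}
\widetilde H_k(F_kZ(S))=\Lambda^kV(S),\qquad\widetilde H_k(F_kZ(S)/F_{k-1}Z(S))=\Lambda^k\Z^S.
\end{equation}
By Lemma \ref{filt}, an admissible pair gives maps $S^W\wedge F_kZ(S_u)\to F_{k+d(u,w)}Z(S_w)$. We remove the twist by $S^W$ in the generality that Section 9 will need.

\begin{definition}
A system is a nonsymmetric multicategory $\M$ with the following data.
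\begin{itemize}
\item Each object $x$ has a nonempty set $S_x$ of circles from a resolution of a fixed diagram.
\item Each operation $\omega\colon(x_1,\dots,x_l)\to y$ is assigned a union of components of a face, with inputs $\bigsqcup S_{x_i}$ and outputs $S_y$, compatibly with composition.
\item Certain objects are called initial. Each object $y$ is the target of exactly one operation $\omega_y$ all of whose inputs are initial.
\end{itemize}
\end{definition}

The cube is a system with only unary operations and with initial object $0$. For any system, Lemmas \ref{comp} and \ref{contr} give a topological multicategory with the same objects and with contractible spaces of operations $P(\omega)$.

Choose an integer $k(x)$ for each initial object. This extends uniquely to all objects so that $k(y)=\sum k(x_i)+d(\omega)$ for every operation. Let $Y(x)$ be the following orthogonal spectrum. Its $N$th space is the bundle over $P(\omega_x)$ with fiber
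\[\Map_*\big(S^W,\ S^N\wedge F_{k(x)}Z(S_x)\big),\]
with the section of constant maps collapsed. The base is contractible, so
\[Y(x)\simeq\Sigma^{-d(\omega_x)}\Sigma^\infty F_{k(x)}Z(S_x).\]

Let $p=(W,f)\in P(\omega)$, and let $\gamma_i\in Y(x_i)$ lie over $p_i\in P(\omega_{x_i})$. Then
\[f\circ(\mathrm{id}_{S^W}\wedge\gamma_1\wedge\dots\wedge\gamma_l)\]
is a point of $Y(y)$ lying over $p\circ(p_1,\dots,p_l)\in P(\omega_y)$. This defines a strict action of the topological multicategory on $Y$. Since the spaces $P(\omega)$ are contractible, we may regard $Y$ as a multifunctor from $\M$ to the $\infty$-category of spectra.

For the cube with $k(0)=k$, we call the resulting cube of spectra $Y_k(D)$. Using $F_l/F_{l-1}$ in place of each $F_l$ gives a cube $G_k(D)$. The vertices of both cubes are wedges of $k$-spheres.

\begin{definition}
Let $j=|S_0|-2k+n_+-2n_-$. Then $\X^j(D)$ and $\rX^{j-1}(D)$ are the Spanier-Whitehead duals of $\Sigma^{n_--k}\tfib G_k(D)$ and $\Sigma^{n_--k}\tfib Y_k(D)$, where $\tfib$ is the total homotopy fiber. In quantum gradings of the other parity the spectra are zero.
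\end{definition}

\begin{lemma}\label{face}
Consider a face of the cube with initial vertex $v$, corresponding to a partially resolved diagram $D'$. The restriction of $Y_k(D)$ to this face is equivalent to $\Sigma^{-d(0,v)}Y_{k+d(0,v)}(D')$. The same holds for $G$, and for a cube of unary operations in any system.
\end{lemma}

\begin{proof}
The admissible pairs within the face are those of $D'$. Fix $(W_0,f_0)\in P(\omega_v)$. Composition with this pair maps the fiberwise $W_0$-fold loops of the cube of $D'$ to the restricted cube. The map commutes with the actions, and it is an equivalence at each vertex by Lemma \ref{contr}.
\end{proof}

\section{The Sign Assignment}

Filtering the cube by $|u|$ gives cell structures on $\X^j(D)$ and $\rX^j(D)$. By \eqref{hom}, their cochain groups are those of Section 2, with the correct gradings.

\begin{prop}\label{signs}
The cellular cochain complexes are the unreduced and reduced odd Khovanov complexes.
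\end{prop}

\begin{proof}
The reduced case follows from the unreduced case by restriction to $\Lambda^*V$. We first compute the maps induced by the standard admissible pairs on the edges of the cube.

For a merge, $W=0$ and $f^W(r_1,r_2)=\max(r_1,r_2)$. This identifies the two variables.

For a split, the arrow orders the outputs, and we orient $W$ by the coordinate $\tau=\theta_{C_2}-\theta_{C_1}$. Then $f^W(\tau,0)$ is $(\tau,0)$ for $\tau\ge0$ and $(0,-\tau)$ for $\tau\le0$. So $1\mapsto x_{C_1}-x_{C_2}$. The image of the other generator is determined by compatibility with the Koszul differential, which is injective on $\Lambda^2\Z^2$. The edge map is therefore $\xi\mapsto(x_{C_1}-x_{C_2})\wedge\xi$.

Orient the bundle $W_u$ over each $P(0,u)$. For an edge $e$ from $u$ to $w$, let $\epsilon(e)=\pm1$ record whether addition $W_e\oplus W_u\to W_w$ preserves orientation. Then $e$ acts on $H_k(G_k(D))$ by $\epsilon(e)$ times the map above. (The Koszul sign $(-1)^{kd(e)}$ is absorbed by rescaling each vertex $u$ by $(-1)^{kd(0,u)}$.) These cubes commute for every $k$. So $\epsilon$, multiplied by the usual signs of a total complex, makes every square other than a ladybug anticommute.

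Consider a ladybug with crossings $c,c'$ and component $\Gamma$. The plane $H_\Gamma/B_\Gamma$ has signature $(1,1)$. The two splitting edges give oriented lines $W$, which project to the lines spanned by the classes $\ell,\ell'$ of their second outputs. These classes are isotropic. They are independent because $\alpha_c(\ell)\ne0=\alpha_c(\ell')$ and $\alpha_{c'}(\ell')\neq0$. Hence $Q(\ell,\ell')\ne0$.

The product of the four signs $\epsilon(e)$ is $+1$ exactly when the two orientations agree in the family of nonnegative lines. This happens exactly when $Q(\ell,\ell')>0$. That condition is invariant under orientation-preserving homeomorphisms of $S^2$, and under reversing all edges of $\Gamma$. It changes when one arrow is reversed, since this negates $\ell$ or $\ell'$. So we have an edge assignment.
\end{proof}

\begin{remark}
Suppose we trivialize the bundles $W_u$ instead of only orienting them. Then each edge gives a matrix and each square gives a path of matrices. The determinants give $\epsilon$, and the paths play the role of the frame assignment in \cite{Tao}. Lemma \ref{contr} replaces the computation of their coherence conditions.
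\end{remark}

\section{Invariance}

For generators $x$ over $u$ and $y$ over $w\ge u$, write $x\preceq y$ if on each component $\Gamma$ of $D_{uw}$ the generator $y$ has exactly $d(\Gamma)$ more labels $X$ than $x$ does. Equivalently, $y$ occurs in the image of $x$ under the even Khovanov TQFT. This is the partial order of \cite{LS}.

The quotient $F_l/F_{l-1}$ is a wedge of spheres indexed by generators. By Lemma \ref{filt}, applied to each component, an admissible map sends the sphere of $x$ into the wedge of the spheres of those $y$ with $x\preceq y$. So every upward closed set of generators spans a subcube of $G_k(D)$, and its complement spans the quotient cube.

For example, fix a basepoint $p$ on $D$. The generators labelling the circle through $p$ by $X$ form an upward closed set. Let $G^p_k(D)$ be the quotient cube.

\begin{lemma}\label{based}
The composite $Y_k(D)\to G_k(D)\to G_k^p(D)$ is an equivalence.
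\end{lemma}

\begin{proof}
At each vertex it induces an exterior power of the isomorphism $V(S)\to\Z^S/\langle x_p\rangle$ on homology.
\end{proof}

We use the following combinatorial fact, which is the content of the proofs of \cite[Propositions 6.2--6.4]{LS}. It is carried over to the odd complex in \cite[Section 5]{SSS}.

\begin{lemma}[\cite{LS}, \cite{SSS}]\label{cancel}
Any two diagrams of a link are related by three moves and their inverses: adding a curl, adding a Reidemeister II pair, and inserting the six-crossing braid that expresses the braid relation. Let $D'$ be obtained from $D$ by one of these moves. Then one can successively delete sets of generators of $D'$ so that:
\begin{itemize}
\item Each deleted set is upward or downward closed among the remaining generators, and spans an acyclic complex.
\item What remains is the set of generators over a face whose diagram is $D$. For the curl, the face has one additional circle with a fixed label.
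\end{itemize}
The same holds for the generators with a fixed label at a basepoint away from the move.
\end{lemma}

In each step, acyclicity comes from merging a small circle labelled $1$ or splitting off a small circle labelled $X$. These maps are isomorphisms for any choice of signs.

\begin{proof}[Proof of Theorem \ref{thm1}]
The cochain complexes are identified in Proposition \ref{signs}. The skein cofiber sequences come from two opposite faces of the cube, by Lemma \ref{face}.

Each deletion in Lemma \ref{cancel} passes to a subcube or a quotient cube of $G_k(D')$ or $G^p_k(D')$. It preserves the homology of the total fiber, and hence its homotopy type. By Lemma \ref{face} and Definition \ref{adm}(3), the remaining cube is a suspension of the cube for $D$. After normalization the gradings agree, since they agree on cochains. This proves invariance of $\X^j$, and Lemma \ref{based} gives invariance of $\rX^j$.
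\end{proof}

\section{Products and Mirrors}

\begin{proof}[Proof of Theorem \ref{thm3}]
(1) There is a cofiber sequence of cubes $Y_k(D)\to G_k(D)\to\Sigma Y_{k-1}(D)$. By Lemma \ref{based} the first map has a retraction, so the sequence splits.

(2) Place diagrams $D_1,D_2$ side by side. The spaces of admissible pairs are products, and $Z(S\sqcup S')=Z(S)\wedge Z(S')$. So smash product gives a map of cubes
\[\bigvee_{k_1+k_2=k}G_{k_1}(D_1)\wedge G_{k_2}(D_2)\to G_k(D_1\sqcup D_2),\]
which is an equivalence at each vertex.

(3) Choose the diagrams so that a saddle in the unbounded region forms the connected sum. Regard this saddle as an additional crossing. It is a merge at every vertex, so by Lemma \ref{face} we have maps
\[\bigvee_{k_1+k_2=k}Y_{k_1}(D_1)\wedge Y_{k_2}(D_2)\to Y_k(D_1\sqcup D_2)\to Y_k(D_1\#D_2).\]
At a vertex, the composite induces an exterior power of the map $V(S)\oplus V(S')\to V(S\vee S')$, where $S\vee S'$ identifies the two merged circles. This map is an isomorphism.

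(4) By (1) it suffices to treat the reduced spectra. As in \cite{LLS}, we build a pairing from a cobordism. We work with total fibers summed over $k$, and suppress suspensions.

Place $D$ in the upper half-plane as a stack of cups, caps and crossings, with a basepoint $p$ on the top cap. Let $\bar D$ and $\bar p$ be the reflections in the horizontal axis. We use the quotient cubes in which the circles through $p$ and $\bar p$ are labelled $1$. By the proof of (2), this cube for $D\sqcup\bar D$ is $G^p(D)\wedge G^{\bar p}(\bar D)$.

Now remove the elementary pieces in mirror pairs, working outward from the axis.
\begin{itemize}
\item A cup and its reflection are removed by a saddle, which gives a map by Lemma \ref{face}.
\item A cap and its reflection form a circle. It is removed by a death, which is the projection to the summand where that circle is labelled $X$.
\item A crossing and its reflection form a Reidemeister II pair. Of its two middle resolutions, one consists of parallel strands and the other contains a small circle. First take the quotient by the top resolution together with the generators labelling the small circle $1$. The parallel resolution then includes into this quotient. Both maps are equivalences. On chains, the resulting equivalence vanishes on the top and bottom resolutions. It is the identity on the parallel resolution, and is, up to sign, a death followed by a saddle on the other middle resolution.
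\end{itemize}
We stop when only the circle through $p$ and $\bar p$ remains. This gives a pairing
\[\tfib G^p(D)\wedge\tfib G^{\bar p}(\bar D)\to\mathbb S.\]

On chains, the pairing vanishes unless the two resolutions are reflections of each other. In that case it is induced by a cobordism which merges the based circles and joins every other circle to its reflection by an annulus. Odd cobordism maps are independent of the decomposition up to sign (\cite{ORS}, \cite{Put}). So up to sign the pairing takes the top coefficient of the wedge product on $\Lambda^*(\Z^{S_u}/\langle x_p\rangle)$. This is perfect, and it pairs bigrading $(i,j)$ with $(-i,-j)$. Its adjoint is thus a homology isomorphism of finite spectra, and hence an equivalence.
\end{proof}

\section{Mutation}

The three mutating involutions of a Conway sphere are conjugate under half twists, and half twists can be absorbed into the two tangles (see \cite{Weh}). So we may assume that $D$ consists of a tangle $T$ in a round disk and a tangle $T'$ outside it, joined by four radial strands. The mutant $D^\rho$ is obtained by rotating $T$ through $\pi$ in the plane. This rotation preserves the checkerboard coloring, the numbers $n_\pm$, and each of the two planar matchings of the four ends. In particular, corresponding resolutions of $D$ and $D^\rho$ have the same number of circles.

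We will write $\tfib Y_k(D)$ as a tensor product over an algebra, and then show that the rotation acts trivially on this algebra.

Insert $m$ concentric annuli between $T$ and $T'$. We call them \textit{necks} and number them $1,\dots,m$ outward. Each neck contains two crossings. In odd necks these join strands $1,2$ and strands $3,4$. In even necks they join strands $2,3$ and strands $4,1$. We choose the crossings so that $0$-resolving both \textit{cuts} the neck, capping off each side by the corresponding matching. Then $1$-resolving both \textit{opens} the neck to four radial strands.

This diagram carries the following system.
\begin{itemize}
\item An object is a pair $(i,i')$ with $0\le i<i'\le m+1$, together with a resolution $u$ of $T$ if $i=0$ and a resolution $u'$ of $T'$ if $i'=m+1$. Its circles are those lying between necks $i$ and $i'$, when these two are cut and the necks between them are open. Here $0$ stands for the center and $m+1$ for infinity.
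\item There is one operation $\big((i_0,i_1),\dots,(i_{l-1},i_l)\big)\to(i_0,i_l)$ whenever the resolutions of the target are at least those of the source. It opens the necks $i_1,\dots,i_{l-1}$ and changes the resolutions of $T$ and $T'$.
\item The initial objects are the pairs $(i,i+1)$, with $u=0$ or $u'=0$ where applicable.
\end{itemize}
We abbreviate the objects involving the tangles as $(u,i)$, $(i,u')$ and $(u,u')$.

Set $k(i,i+1)=0$ for $1\le i<m$. For $1\le i<i'\le m$, the object $(i,i')$ has one circle if $i'-i$ is odd and two if it is even. The formula for $d$ then gives
\begin{equation}\label{kvals}
k(i,i')=\lfloor(i'-i)/2\rfloor,\qquad k(u,i+2)=k(u,i)+1.
\end{equation}
We make the remaining choices in the following order.
\begin{itemize}
\item Take $k$ on the innermost initial object so negative that $k(u,1),k(u,2)<0$ for all $u$.
\item Take $m$ so large that $k(u,m-1)$ and $k(u,m)$ exceed the number of closed circles in the resolution $u$ of $T$, for all $u$.
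\item Choose $k$ on the outermost initial object so that $k(u,u')$ has a prescribed value $k_0$ when $u=0$ and $u'=0$.
\end{itemize}
By Lemma \ref{face}, the cube $(u,u')\mapsto Y(u,u')$ is a suspension of $Y_{k_0}(D)$. The same choices work for $D^\rho$, with the same suspension.

Let $\mathcal V$ be the $\infty$-category of upper triangular $m\times m$ matrices of spectra, with the matrix product. The spectra $Y(i,i')$ for $1\le i<i'\le m$ form a nonunital algebra in $\mathcal V$. Let $A$ be its unitalization, so that $A(i,i)=\mathbb S$. The rows $M_u=(Y(u,i))_i$ form a cube of right $A$-modules, and the columns $N_{u'}=(Y(i,u'))_i$ form a cube of left $A$-modules.

The relative tensor product $M_u\otimes_AN_{u'}$ is the homotopy colimit of
\[Y(u,i_1)\wedge Y(i_1,i_2)\wedge\dots\wedge Y(i_l,u')\]
over the nonempty subsets $\{i_1<\dots<i_l\}$ of $\{1,\dots,m\}$. The remaining operations of the system give a map of cubes
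\begin{equation}\label{glue}
M_u\otimes_AN_{u'}\to Y(u,u').
\end{equation}

\begin{prop}\label{gluing}
The map \eqref{glue} is an equivalence.
\end{prop}

\begin{proof}
Fix $u$, and let $O$ be the set of closed circles in this resolution of $T$. Call $i$ \textit{matched} if the matching of neck $i$ is the one formed by the two arcs of the resolution.

For matched $i$, the object $(u,i)$ consists of $O$ and two more circles. Each of these two meets exactly one crossing of neck $i$. So for any object $(i,z)$, where $z$ is a neck or a resolution of $T'$, the operation
\[\big((u,i),(i,z)\big)\to(u,z)\]
consists of two merges. It follows that $k(u,z)=k(u,i)+k(i,z)$ and $S_{(u,z)}=O\sqcup S_{(i,z)}$.

For $C\in O$ put $y_C=x_C-x_*$, where $*$ is the circle through the first end of $T$. For $J\subset O$ let $y_J$ be the wedge product of the $y_C$ with $C\in J$. Then
\begin{equation}\label{dec}
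\Lambda^{k(u,z)}V(S_{(u,z)})=\bigoplus_{J\subset O}y_J\wedge\Lambda^{k(u,z)-|J|}V(S_{(u,z)}\setminus O).
\end{equation}
By \eqref{kvals} and our choices, there is a unique matched $i_J\in\{1,\dots,m\}$ with $k(u,i_J)=|J|$. Since $Y(u,i_J)$ is a wedge of spheres of one dimension, its homology class $y_J$ is represented by a map from a sphere. Up to a common suspension, these maps define a map of right modules
\begin{equation}\label{free}
\bigvee_{J\subset O}A(i_J,-)\to M_u.
\end{equation}

We check \eqref{free} on homology at a neck $z$.
\begin{itemize}
\item If $z>i_J$, the $J$th summand maps by $\xi\mapsto\pm y_J\wedge\xi$, which is an isomorphism onto the $J$th summand of \eqref{dec}.
\item If $z=i_J$, both summands are $\Z$, and the generator maps to $y_J$.
\item If $z<i_J$, both summands vanish. Indeed, $k(u,i_J)=k(u,i_J+1)=|J|$, so \eqref{kvals} gives $k(u,z)<|J|$.
\end{itemize}
So \eqref{free} is an equivalence. The source of \eqref{glue} is therefore $\bigvee_JY(i_J,u')$, up to the same suspension. On homology, \eqref{glue} is again $\xi\mapsto\pm y_J\wedge\xi$ on the $J$th summand. It is an isomorphism by \eqref{dec} with $z=u'$.
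\end{proof}

\begin{prop}\label{rigid}
An algebra automorphism of $A$ that is homotopic to the identity on each $A(i,i+1)$ is homotopic to the identity as an algebra map.
\end{prop}

\begin{proof}
By \eqref{hom} and \eqref{kvals}, $A(i,i')$ is contractible when $i'-i\ge3$. For $i'=i+2$ it is a sphere, whose homology is generated by the difference of the two circles. The product
\[A(i,i+1)\wedge A(i+1,i+2)\to A(i,i+2)\]
is a merge followed by a split. It sends $1\otimes1$ to this difference up to sign, so it is an equivalence.

Let $\tau\colon\mathcal V\to\mathcal V$ replace the entries with $i'-i\ge3$ by zero. This is a localization. It is compatible with the product of upper triangular matrices, so it induces a localization on algebras (\cite[Proposition 2.2.1.9]{Lur}).

Let $E$ be the matrix consisting of the entries $A(i,i+1)$ alone, and let $\mathrm{Free}(E)=\bigvee_{l\ge0}E^{\otimes l}$ be the free algebra on it. We have just shown that $A$ is $\tau$-local and that $\mathrm{Free}(E)\to A$ is a $\tau$-equivalence. Hence restriction gives equivalences
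\[\Map_{\mathrm{Alg}}(A,A)\simeq\Map_{\mathrm{Alg}}(\mathrm{Free}(E),A)\simeq\prod_i\Map\big(A(i,i+1),A(i,i+1)\big).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The systems of $D$ and $D^\rho$ agree outside $T$. So they give the same algebra $A$ and the same left module $N=\tfib N_{u'}$. Let $M$ and $M^\rho$ be the total fibers of their cubes of right modules. By Proposition \ref{gluing}, $\tfib Y_{k_0}(D)$ and $\tfib Y_{k_0}(D^\rho)$ are the same suspension of $M\otimes_AN$ and $M^\rho\otimes_AN$, respectively.

Rotation of the plane through $\pi$ takes $T$ to its mutant and takes each neck to itself. It preserves the edge orientations, the form $Q$, and therefore the admissible pairs. It also preserves the skeleta $F_kZ(S)$, whose definition uses no basepoint. So it identifies the two multifunctors on the objects $(i,i')$ with $i'\le m$. That is, it gives an algebra automorphism $\rho$ of $A$ and an equivalence of modules $M\simeq\rho^*M^\rho$.

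The object $(i,i+1)$ is initial and has one circle, so $A(i,i+1)=\Sigma^\infty S^0$, and $\rho$ acts on it as the identity. By Proposition \ref{rigid}, $\rho$ is homotopic to the identity of $A$. Hence $M\simeq M^\rho$ as $A$-modules, and
\[M\otimes_AN\simeq M^\rho\otimes_AN.\]
Since $k_0$ was arbitrary, $\rX^j(D)\simeq\rX^j(D^\rho)$ for all $j$. The unreduced case follows from Theorem \ref{thm3}(1).
\end{proof}

\section{Steenrod Squares}

\begin{proof}[Proof of Corollary \ref{cor}]
The odd and even complexes agree modulo $2$, so $H^*(\X^j(L);\Z/2)$ is Khovanov homology with $\Z/2$ coefficients. Mutation invariance and the Cartan formula follow from Theorems \ref{thm2} and \ref{thm3}(2).

The reduced odd Khovanov homology of $8_{19}$ has a $\Z/2$ summand (see \cite{ORS}, \cite{Shu}). So there is a reduced mod $2$ class $x$ with $Sq^1x\ne0$. By Theorem \ref{thm3}(3), $x^{\otimes n}$ is a class for the connected sum of $n$ copies of $8_{19}$. In the Cartan formula for $Sq^n(x^{\otimes n})$, the term $(Sq^1x)^{\otimes n}$ is nonzero, and it is the only term in its K\"unneth summand. Thus $Sq^n\ne0$ on the reduced theory, and by Theorem \ref{thm3}(1) on the unreduced theory. For $n\ge2$ this is impossible for a wedge of Moore spectra.
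\end{proof}

\end{document}
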